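# The exact localization threshold for non-periodic Wannier bases

Claude

*Autonomous unpublished manuscript*

**Abstract.** The localization dichotomy conjecture predicts that a two-dimensional insulator, periodic or not, has a Wannier basis with uniformly bounded second moments only if its Chern marker vanishes. We disprove this and find the exact threshold in every dimension $d\ge2$. Localization with a weight $G$ forces the existence of an exponentially localized basis if and only if $\int^\infty r^{d-1}G(r)^{-1}dr<\infty$. We also show that the conjecture becomes true if the Wannier centres are required to have the same density as the occupied states. This last result gives the classical Balian–Low theorem for Gabor Riesz bases over arbitrary sets.

## 1. Introduction

### Setting

A *space* is a separable Hilbert space $H=L^2(\Omega,\nu)$ with a measurable position map $X:\Omega\to\mathbb R^d$ such that $\sup_z\nu\{|X-z|\le1\}<\infty$. Examples are $L^2(\mathbb R^d;\mathbb C^N)$ and $\ell^2(\mathbb Z^d;\mathbb C^N)$. A function $h$ on $\mathbb R^d$ acts on every space as multiplication by $h(X)$.

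Throughout, $P$ is an orthogonal projection on a space $H$ whose integral kernel satisfies
$$|P(\omega,\omega')|\le Ce^{-\beta|X(\omega)-X(\omega')|},\qquad \beta>0. \tag{1}$$
Fermi projections of gapped magnetic Schrödinger operators have this property [MMP]. The number of states in $S\subset\mathbb R^d$ is $\mathcal N(S)=\|1_SP\|_{HS}^2$. By (1), $\mathcal N(B(z,r))\le Cr^d$ for $r\ge1$.

Let $(\psi_p)_{p\in I}$ be a Riesz basis of $\operatorname{Ran}P$ with centres $\gamma_p\in\mathbb R^d$. We call it a *Wannier basis* if it is orthonormal. Its *tail* is
$$T(r)=\sup_p\|1_{\{|X-\gamma_p|>r\}}\psi_p\|^2 .$$
A *weight* is a nondecreasing function $G:[0,\infty)\to[1,\infty)$ with $G(r+s)\le C_GG(r)G(s)$. The basis is *$G$-localized* if
$$\sup_p\|G(|X-\gamma_p|)^{1/2}\psi_p\|<\infty .$$
It is *$s$-localized* if this holds with $G(r)=(1+r)^{2s}$, and *exponentially localized* if it holds with $G(r)=e^{ar}$ for some $a>0$.

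For $d\ge2$ and a cube $Q$, put
$$c(P,Q)=\frac{2\pi i}{|Q|}\operatorname{tr}\big(1_QP\,[[X_1,P],[X_2,P]]\,P1_Q\big).$$
The *Chern marker* is $C(P)=\lim_{L\to\infty}c(P,[-L,L)^d)$, when the limit exists.

### The problem and the best previous results

Marcelli, Monaco, Moscolari and Panati [MMMP, MMP] made the following conjecture. We use the formulation of [LS1].

**Localization dichotomy conjecture.** *For $d=2$ the following are equivalent.*

- (a) *$P$ has an exponentially localized Wannier basis.*
- (b) *$P$ has a $1$-localized Wannier basis.*
- (c) *$C(P)=0$.*

For periodic projections and periodic bases this is a theorem of Monaco, Panati, Pisante and Teufel [MPPT]. Without periodicity, the following was known.

- In $d=2$, an $s$-localized Wannier basis implies (c) if $s>4$ [MMP]. Lu and Stubbs [LS1] improved this to $s>1$. Both papers state the case $s=1$ as open.
- In $d=2$, an $s$-localized Wannier basis implies (a) if $s>5/2$ [LS2].
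- In any dimension, $s>d/2$ implies that $P$ is trivial in the $K$-theory of the Roe algebra, by Rossi and Panati [RP].
- Bols [Bol] recently proved (a)$\Leftrightarrow$(c) on $\ell^2(\mathbb Z^2;\mathbb C^N)$. He also showed on $\mathbb Z^d$ that decay faster than every power can be upgraded to exponential decay.

These results leave the status of (b) undecided.

### New results

**Theorem A.** *Suppose $\operatorname{Ran}P$ has a Riesz basis with $\int_0^\infty r^{d-1}T(r)\,dr<\infty$. Then $P$ has an exponentially localized Wannier basis with the same centres. This applies in particular to any $G$-localized Riesz basis with*
$$\int_1^\infty \frac{r^{d-1}}{G(r)}\,dr<\infty. \tag{2}$$

**Theorem B.** *Let $G$ be a weight for which (2) fails, and suppose that $\liminf_{r\to\infty}r^{-d}\mathcal N(B(0,r))>0$. Then $P$ has a $G$-localized Wannier basis with distinct, uniformly separated centres. If $\inf_z\mathcal N(B(z,r_0))>0$ for some $r_0$, the set of centres can be taken to be $L\mathbb Z^d$ for any sufficiently large $L$.*

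Thus the weight $(1+r)^d\log(e+r)$ can be achieved whatever the topology of $P$. The weight $(1+r)^d\log^{1+\varepsilon}(e+r)$ already yields an exponentially localized basis. In every dimension $d\geq 2$ there are projections covered by Theorem B that have no exponentially localized basis (Section 6), so (2) is the exact threshold.

**Theorem C.** *Let $d\ge2$, and let $Q_n$ be cubes with side lengths tending to infinity. Suppose $\operatorname{Ran}P$ has a Riesz basis with $T(r)\to0$ and*
$$\sup_p\|(X_j-\gamma_{p,j})\psi_p\|<\infty\quad(j=1,2), \tag{3}$$
$$\sum_{\gamma_p\notin Q_n}\|1_{Q_n}\psi_p\|^2=o(|Q_n|). \tag{4}$$
*Then $c(P,Q_n)\to0$. For a Wannier basis with $T(r)\to0$, condition (4) is equivalent to the sum rule*
$$\#\{p:\gamma_p\in Q_n\}=\mathcal N(Q_n)+o(|Q_n|). \tag{5}$$

This suggests replacing (b) by the following condition.

- (b′) *$P$ has a $1$-localized Wannier basis satisfying (5) for $Q_n=[-n,n)^2$.*

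**Corollary D.** *Let $d=2$.*

1. *If $C(P)\ne0$, then (b) holds, even with the weight $(1+r)^2\log(e+r)$, while (a) and (c) fail. For the lowest Landau level the centres can be taken to form a square lattice. So the conjecture is false, even if the centres must form a Delone set.*
2. *Conditions (a), (b′) and (c) are equivalent, in the continuum as well as on the lattice.*
3. *Condition (b) holds for every $P$.*

The implication (c)$\Rightarrow$(a) and part 3 use the theorem of Bols, which we transfer from the lattice in Section 7. Theorems A–C, part 1, and the next corollary do not depend on it.

Write $\pi(x,\xi)g(t)=e^{2\pi i\xi\cdot t}g(t-x)$.

**Corollary E.**

1. *Let $\Lambda\subset\mathbb R^{2m}$ be any set. If $(\pi(\lambda)g)_{\lambda\in\Lambda}$ is a Riesz basis of $L^2(\mathbb R^m)$, then $\|t_jg\|_2\,\|\xi_j\hat g\|_2=\infty$ for every $j$.*
2. *Let $G$ be a weight. The space $L^2(\mathbb R^m)$ has an orthonormal basis (equivalently, a Riesz basis) with*
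$$\sup_p\Big(\int G(|t-a_p|)|f_p|^2dt+\int G(|\xi-b_p|)|\hat f_p|^2d\xi\Big)<\infty$$
*for some points $a_p,b_p$ if and only if $\int_1^\infty r^{2m-1}G(r)^{-1}dr=\infty$.*

Part 1 is classical for $\Lambda=\mathbb Z^2$, and was proved for symplectic lattices in [GHHK]. The results I know for arbitrary sets [AFK, GOR, LMZ] exclude windows in the Feichtinger algebra $M^1$. Finite second moments do not imply membership in $M^1$.

Part 2 improves Bourgain's basis [Bou] by a logarithm. It closes the gap between that basis and the non-existence theorem of Gröchenig and Malinnikova [GM] for $G(r)=(1+r)^{2m+\varepsilon}$.

### Origin of the methods

The starting point is the two-part argument of [GM]. One part truncates a localized Riesz basis and recovers a much better localized basis by inverse-closedness. The other part, going back to Steger and Battle [Ba], takes the trace of a commutator in that basis.

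Theorems A and C carry these two parts to their endpoints. In Theorem A we replace the norm estimate for the truncation error by a variance estimate, modelled on the mollification of VMO maps [BN]. In Theorem C we replace commutators by finite differences, measured with a trace per unit volume. Theorem B develops Bourgain's idea of spreading a missing vector over many well-localized ones.

## 2. Preliminaries

For a bounded operator $A$ between spaces, set
$$\alpha_t(A)=e^{it\cdot X}Ae^{-it\cdot X},\qquad \partial_jA=i[X_j,A].$$
By (1) and the Schur test, $\partial_jP$ is bounded and self-adjoint, and
$$\|\alpha_t(P)-P\|\le C|t|,\qquad \Big\|\alpha_t(P)-P-\sum_jt_j\partial_jP\Big\|\le C|t|^2. \tag{6}$$

Let $\|A\|_{(a)}=\sup_h\|e^{ah}Ae^{-ah}\|$, where $h$ runs over bounded real $1$-Lipschitz functions on $\mathbb R^d$. This quantity is submultiplicative, invariant under adjoints, and nondecreasing in $a$. Call $A$ *local* if it is finite for some $a>0$.

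Sums, products and adjoints of local operators are local, and $P$ is local by the Schur test. By monotone convergence,
$$\|e^{ah}Af\|\le\|A\|_{(a)}\|e^{ah}f\|\quad\text{for every $1$-Lipschitz }h\ge0. \tag{7}$$

The next lemma is a standard fact of Combes–Thomas and Jaffard type.

**Lemma 1.** *If $S$ is local, positive and invertible, then $S^{-1/2}$ is local.*

*Proof.* Put $B=1-S/\|S\|$. Then $\|B\|<1$, and the binomial series gives
$$S^{-1/2}=\|S\|^{-1/2}\sum_{k\ge0}b_kB^k,\qquad 0\le b_k\le1. \tag{8}$$
The three lines theorem, applied to $z\mapsto e^{zh}Be^{-zh}$, gives $\|B\|_{(\theta a)}\le\|B\|^{1-\theta}\|B\|_{(a)}^\theta$. This is less than $1$ for small $\theta>0$, so (8) converges in $\|\cdot\|_{(\theta a)}$. ∎

For a Riesz basis of $\operatorname{Ran}P$, define $W:\ell^2(I)\to H$ by $W\delta_p=\psi_p$. There is $\kappa>0$ with
$$\|Wc\|^2\ge\kappa\|c\|^2,\qquad\|W^*f\|^2\ge\kappa\|Pf\|^2. \tag{9}$$

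**Lemma 2** (compare [GM, LS1]). *If $T(r)\to0$, then $\sup_z\#\{p:|\gamma_p-z|\le1\}<\infty$.*

*Proof.* Choose $r$ with $T(r)\le\kappa/2$, and let $B=B(z,r+2)$. Each index being counted has $\|1_B\psi_p\|^2\ge\kappa/2$. On the other hand,
$$\sum_p\|1_B\psi_p\|^2=\|1_BPW\|_{HS}^2\le\|W\|^2\mathcal N(B)\le C.\qquad∎$$

In this situation $\ell^2(I)$ is itself a space, with position map $p\mapsto\gamma_p$. By (7), a local isometry $U:\ell^2(I)\to H$ gives an exponentially localized orthonormal system $(U\delta_p)$.

## 3. Proof of Theorem A

Since $T$ is nonincreasing, the hypothesis is equivalent to
$$\sum_{k\ge0}2^{kd}T(2^k)<\infty. \tag{10}$$
In particular Lemma 2 applies. A $G$-localized basis has $T\le C/G$, which justifies the last sentence of the theorem.

**Step 1: a smooth truncation.** Fix a real $\eta\in C_c^\infty(B(0,1))$ with $\|\eta\|_2=1$. For $R=2^n$ put
$$\eta_{R,z}(x)=R^{-d/2}\eta((x-z)/R),\qquad dm_R(t)=|\widehat{\eta_{R,0}}(t)|^2dt.$$
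In this section the Fourier transform has kernel $(2\pi)^{-d/2}e^{-it\cdot x}$. Thus $m_R$ is a probability measure, and $\int|t|^2dm_R=CR^{-2}$.

Define $M_R(A)=\int\alpha_t(A)\,dm_R(t)$ as a strong integral. Plancherel's theorem in the variable $z$ gives
$$\langle g,M_R(A)f\rangle=\int\langle\eta_{R,z}g,A\eta_{R,z}f\rangle\,dz. \tag{11}$$
We have $\int\|\eta_{R,z}f\|^2dz=\|f\|^2$. Also $|h-h(z)|\le R$ on the support of $\eta_{R,z}$ for every $1$-Lipschitz $h$. Hence (11) gives $\|M_R(A)\|_{(1)}\le e^{2R}\|A\|$, so $M_R(A)$ is local.

Define a seminorm by
$$v_R(A)^2=\sup_{\|f\|=1}\int\|(\alpha_t(A)-M_R(A))f\|^2dm_R(t).$$
The integral is the variance of the random vector $\alpha_t(A)f$. Therefore
$$\|M_R(A)f\|^2\ge\int\|\alpha_t(A)f\|^2dm_R-v_R(A)^2\|f\|^2. \tag{12}$$
A variance is at most the mean square distance to any fixed vector. Choosing that vector to be $Af$ gives
$$v_R(A)^2\le\int\|\alpha_t(A)-A\|^2dm_R. \tag{13}$$
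Choosing it to be $0$ and applying (11) to $A^*A$ gives
$$v_R(A)\le\sup_z\|A1_{B(z,R)}\|. \tag{14}$$

**Step 2: $v_R(W)$ and $v_R(W^*)$ tend to zero.** Write $W=W_0+\dots+W_n+F$. Here $W_0\delta_p$, $W_k\delta_p$ ($k\ge1$) and $F\delta_p$ are the restrictions of $\psi_p$ to
$$\{|X-\gamma_p|\le1\},\qquad\{2^{k-1}<|X-\gamma_p|\le2^k\},\qquad\{|X-\gamma_p|>R\},$$
respectively. Put $\epsilon_0=\|W\|$ and $\epsilon_k^2=2^{kd}T(2^{k-1})$ for $k\ge1$. By (10), $\epsilon_k\to0$.

We have
$$(\alpha_t(W_k)-W_k)\delta_p=(e^{it\cdot(X-\gamma_p)}-1)W_k\delta_p.$$
By Lemma 2, at most $C2^{kd}$ of these functions are nonzero at any point. Cauchy–Schwarz gives $\|\alpha_t(W_k)-W_k\|\le C|t|2^k\epsilon_k$, and the adjoint has the same norm. By (13),
$$\sum_{k\le n}\big(v_R(W_k)+v_R(W_k^*)\big)\le C\sum_{k\le n}2^{k-n}\epsilon_k\longrightarrow0 .$$

For $F$ we use (14). Let $B=B(z,R)$. First,
$$\|F1_B\|_{HS}^2\le CR^dT(R)\longrightarrow0.$$
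Next consider $\|F^*1_B\|_{HS}^2=\sum_p\|1_BF\delta_p\|^2$. The centres with $|\gamma_p-z|\le2R$ contribute at most $CR^dT(R)$. For $k\ge n$, those with $2^{k+1}<|\gamma_p-z|\le2^{k+2}$ contribute at most $C2^{kd}T(2^k)$. Hence
$$\|F^*1_B\|_{HS}^2\le C\sum_{k\ge n}2^{kd}T(2^k)\longrightarrow0.$$
Both bounds are uniform in $z$, which proves the claim.

**Step 3: the truncated system is a basis.** Let $V=M_R(W)$, so that $V^*=M_R(W^*)$. By (9), (12) and Step 2,
$$\|Vc\|^2\ge(\kappa-o(1))\|c\|^2\qquad(R\to\infty).$$
For $f\in\operatorname{Ran}P$, (9) and (6) give
$$\|\alpha_t(W^*)f\|^2\ge\kappa\langle f,\alpha_t(P)f\rangle\ge\kappa(1-C|t|)\|f\|^2.$$
So (12) gives $\|V^*f\|^2\ge(\kappa-o(1))\|f\|^2$ on $\operatorname{Ran}P$. Finally,
$$(1-P)V=\int(\alpha_t(P)-P)\,\alpha_t(W)\,dm_R$$
has norm $O(1/R)$.

Fix $R$ large. Then $PV:\ell^2(I)\to\operatorname{Ran}P$ and its adjoint are both bounded below, so $PV$ is an isomorphism. By Lemma 1,
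$$U=PV(V^*PV)^{-1/2}$$
is a local isometry onto $\operatorname{Ran}P$. The vectors $U\delta_p$ form the required basis. ∎

## 4. Proof of Theorem B

The function $\log(C_GG)$ is nondecreasing and subadditive, so $r^{-1}\log G(r)$ has a limit as $r\to\infty$. Since (2) fails, the limit is zero. Thus
$$G(r)\le C_ae^{ar}\quad\text{for every }a>0. \tag{15}$$

**Step 1: a sparse orthonormal system.** We first find $c,r_0>0$ and a set $M\subset\mathbb R^d$ with two properties:

- $\mathcal N(B(y,r_0))\ge c$ for all $y\in M$;
- for each $L\ge1$, $M$ contains an $L$-separated set $\Gamma$ with $\liminf_{r\to\infty} r^{-d}\#(\Gamma\cap B(0,r))>0$.

Under the uniform hypothesis, take $M=\mathbb R^d$ and $\Gamma=L\mathbb Z^d$. In general take $r_0=\sqrt d$ and $M=\{y\in\mathbb Z^d:\mathcal N(B(y,r_0))\ge c\}$. Covering $B(0,r)$ by balls $B(y,r_0)$ gives, for $r\geq1$,
$$\mathcal N(B(0,r))\le Ccr^d+C\#(M\cap B(0,r+r_0)).$$
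For small $c$, the set $M$ therefore has positive lower density in the above sense. So does any maximal $L$-separated subset $\Gamma$ of $M$.

Let $y\in M$, $B=B(y,r_0)$ and $B'=B(y,\rho)$. By (1), we can choose $\rho$ independent of $y$ with $\|1_BP(1-1_{B'})\|_{HS}^2\le c/2$. Then
$$\tfrac12\mathcal N(B)\le\|1_BP\,P1_{B'}\|_{HS}^2\le\mathcal N(B)\|P1_{B'}\|^2 .$$
Hence there is a unit vector $g_y$ supported in $B(y,\rho)$ with $\|Pg_y\|^2\ge1/3$.

For $L>2\rho$, the map $J:\ell^2(\Gamma)\to H$ given by $J\delta_\gamma=g_\gamma$ is a local isometry. The matrix $J^*PJ$ has diagonal entries at least $1/3$. Its other entries are at most $C_\rho e^{-\beta|\gamma-\gamma'|}$ in modulus. So $J^*PJ\ge1/6$ for all large $L$.

By Lemma 1, $E=PJ(J^*PJ)^{-1/2}$ is a local isometry into $\operatorname{Ran}P$. Thus $P'=P-EE^*$ is a local projection. Fix $a>0$ with $\|E\|_{(a)}$ and $\|P'\|_{(a)}$ finite.

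Apply $P'$ to a dense sequence of functions with bounded support, and use Gram–Schmidt. By (7), this gives an orthonormal basis $(f_j)$ of $\operatorname{Ran}P'$ with $e^{a|X|}f_j\in H$ for each $j$. This basis may be finite or empty, and we need no bound uniform in $j$.

**Step 2: dyadic blocks.** List $\Gamma=\{\gamma_1,\gamma_2,\dots\}$ by nondecreasing modulus. Positive lower density gives $|\gamma_p|\le Kp^{1/d}$ for some $K\ge1$. Put $e_p=E\delta_{\gamma_p}$. For $k\ge0$ define
$$I_k=\{p:2^k\le p<2^{k+1}\},\qquad u_k=2^{-k/2}\sum_{p\in I_k}e_p,$$
$$r_k=K2^{(k+1)/d},\qquad w_k=e^{a(|X|-r_k)_+},\qquad\theta_k=\min\{1,\,2^k/G(2r_k)\}^{1/2}.$$
Since $\int_{2r_k}^{2r_{k+1}}r^{d-1}G(r)^{-1}dr\le C2^k/G(2r_k)$ and (2) fails, we have $\sum_k\theta_k^2=\infty$.

For fixed $j$, dominated convergence gives $\|w_kf_j\|\to1$ as $k\to\infty$. We can therefore choose disjoint sets $S_j$ of nonnegative integers with
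$$\sum_{k\in S_j}\theta_k^2=\infty,\qquad\|w_kf_j\|\le2\quad(k\in S_j). \tag{16}$$
To do so, cut the nonnegative integers into finite intervals on each of which $\sum\theta_k^2\ge1$. Assign infinitely many intervals to each $j$, and then discard finitely many elements of each $S_j$.

**Step 3: absorbing the missing vectors.** If $k$ lies in no $S_j$, put $v_k=u_k$.

For $S_j=\{k_1<k_2<\cdots\}$, put $s_l=\theta_{k_l}$, $c_l=(1-s_l^2)^{1/2}$ and $z_0=f_j$. Define successive rotations
$$v_{k_l}=c_lu_{k_l}+s_lz_{l-1},\qquad z_l=-s_lu_{k_l}+c_lz_{l-1}.$$
By induction, $v_{k_1},\dots,v_{k_l},z_l$ is an orthonormal basis of $\operatorname{span}\{f_j,u_{k_1},\dots,u_{k_l}\}$.

For fixed $l$, (16) gives $\langle z_{l'},z_l\rangle=c_{l+1}\cdots c_{l'}\to0$ as $l'\to\infty$. Hence every $z_l$ lies in the closed span of $(v_k)_{k\in S_j}$. So do $f_j$ and all $u_k$ with $k\in S_j$.

It follows that $(v_k)_{k\ge0}$ is an orthonormal basis of $\overline{\operatorname{span}}\{u_k\}\oplus\operatorname{Ran}P'$. Consider the map on $\operatorname{Ran}E$ that sends $u_k$ to $v_k$ and fixes the vectors orthogonal to all $u_k$. It is unitary from $\operatorname{Ran}E$ onto $\operatorname{Ran}P$. The images of the $e_p$ are
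$$\psi_p=e_p+2^{-k/2}(v_k-u_k),\qquad p\in I_k, \tag{17}$$
and they form an orthonormal basis of $\operatorname{Ran}P$.

**Step 4: localization.** The vectors $e_p$ are uniformly $G$-localized by (7) and (15). The second term of (17) vanishes unless $k\in S_j$ for some $j$.

In that case $\|v_k-u_k\|\le2\theta_k$. Moreover $v_k-u_k=\lambda f_j+Eb$, where $|\lambda|^2+\|b\|^2\le4\theta_k^2$ and $b$ is supported on centres of modulus at most $r_k$. Thus $w_kb=b$. By (7) and (16),
$$\|w_k(v_k-u_k)\|\le2\theta_k\,(2+\|E\|_{(a)}).$$

For $p\in I_k$ we have $|X-\gamma_p|\le2r_k+(|X|-r_k)_+$. By submultiplicativity and (15), $G(|X-\gamma_p|)\le CG(2r_k)w_k^2$. Therefore
$$2^{-k}\big\|G(|X-\gamma_p|)^{1/2}(v_k-u_k)\big\|^2\le C2^{-k}G(2r_k)\theta_k^2\le C,$$
with $C$ independent of $p$. ∎

## 5. Proof of Theorem C

By Lemma 2, $\mathcal K=\ell^2(I)$ is a space. Write $\chi_n=1_{Q_n}$ on both $H$ and $\mathcal K$. On $\mathcal K$ its rank is $O(|Q_n|)$.

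Let $\ell_n$ be the side length of $Q_n$. Separating the centres within distance $r$ of $\partial Q_n$ from the others gives
$$\sum_{\gamma_p\in Q_n}\|(1-\chi_n)\psi_p\|^2\le C(r+1)\ell_n^{d-1}+C|Q_n|T(r).$$
As $r$ is arbitrary,
$$\|(1-\chi_n)W\chi_n\|_{HS}^2=o(|Q_n|). \tag{18}$$
The left side of (4) is $\|\chi_nW(1-\chi_n)\|_{HS}^2$. For an orthonormal basis, $\mathcal N(Q_n)=\sum_p\|\chi_n\psi_p\|^2$, and so
$$\mathcal N(Q_n)-\#\{p:\gamma_p\in Q_n\}=\|\chi_nW(1-\chi_n)\|_{HS}^2-\|(1-\chi_n)W\chi_n\|_{HS}^2.$$
With (18), this proves the equivalence of (4) and (5).

**Step 1: a trace per unit volume.** Call a bounded operator $A$ between any of the spaces $H,\mathcal K$ a *Følner operator* if
$$\|\chi_nA-A\chi_n\|_{HS}^2=o(|Q_n|).$$
This property is preserved by sums, products, adjoints and $\alpha_t$. By (4) and (18), $W$ is Følner. By the rank bound, the Følner operators on $\mathcal K$ form a norm-closed unital $*$-algebra $\mathcal A$.

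Fix a free ultrafilter on $\mathbb N$, and write $\operatorname{Lim}$ for the limit along it. For bounded $A$ on $\mathcal K$ put
$$\tau(A)=\operatorname{Lim}|Q_n|^{-1}\operatorname{tr}(\chi_nA\chi_n).$$
This is a bounded positive functional, and $\tau\circ\alpha_t=\tau$. It is a trace on $\mathcal A$, because for $A,B\in\mathcal A$,
$$\operatorname{tr}(\chi_nAB\chi_n)=\operatorname{tr}(\chi_nA\chi_nB\chi_n)+o(|Q_n|).$$

For bounded $A$ with domain $\mathcal K$, put
$$\|A\|_\tau=\tau(A^*A)^{1/2}=\operatorname{Lim}|Q_n|^{-1/2}\|A\chi_n\|_{HS}.$$
For bounded $B'$ and for $B\in\mathcal A$ we have
$$\|B'AB\|_\tau\le\|B'\|\,\|A\|_\tau\|B\|,\qquad\|B^*\|_\tau=\|B\|_\tau. \tag{19}$$
The inequality follows on replacing $B\chi_n$ by $\chi_nB$. The equality is the trace property.

**Step 2: orthonormalization.** From now on $t\in\mathbb R^2\times\{0\}$. Put $\Delta_tA=\alpha_t(A)-A$, so that
$$\Delta_t(AB)=(\Delta_tA)\alpha_t(B)+A\,\Delta_tB.$$
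By (3), each column $(e^{it\cdot(X-\gamma_p)}-1)\psi_p$ of $\Delta_tW$ has norm at most $C|t|$. Hence $\|\Delta_tW\|_\tau\le C|t|$.

Let $S=W^*W\in\mathcal A$. We have $\Delta_tS=(\alpha_t(W)^*\Delta_tW)^*+W^*\Delta_tW$, so (19) gives $\|\Delta_tS\|_\tau\le C|t|$. For $B=1-S/\|S\|$, it follows that
$$\|\Delta_t(B^k)\|_\tau\le Ck\|B\|^{k-1}|t|.$$
Summing the series (8) shows that $S^{-1/2}\in\mathcal A$ and $\|\Delta_t(S^{-1/2})\|_\tau\le C|t|$. Thus $U=WS^{-1/2}$ is Følner, and
$$U^*U=1,\qquad UU^*=P,\qquad\|\Delta_tU\|_\tau\le C|t|. \tag{20}$$

**Step 3: difference quotients.** The function $t\mapsto\tau(U^*\alpha_t(U))$ is continuous and positive definite. By Bochner's theorem it equals $\int e^{it\cdot y}d\mu(y)$ for a finite positive measure $\mu$ on $\mathbb R^2$. The assignment $\alpha_t(U)\mapsto e^{it\cdot y}$ therefore extends linearly and carries the form $\tau(A^*B)$ to the inner product of $L^2(\mu)$. By (20) and Fatou's lemma, $\int|y|^2d\mu<\infty$.

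For $\varepsilon>0$ and $j=1,2$, let $\alpha^j$ denote $\alpha_t$ with $t$ equal to $\varepsilon$ times the $j$th coordinate vector. Put $D_j=\alpha^j(U)-U$. Then $D_j/\varepsilon$ corresponds to $(e^{i\varepsilon y_j}-1)/\varepsilon$, which converges to $iy_j$ in $L^2(\mu)$ as $\varepsilon\to0$.

This has two consequences. First, $\varepsilon^{-2}\tau(D_1^*D_2)$ tends to the real number $\int y_1y_2\,d\mu$. Hence
$$\operatorname{Im}\tau(D_1^*D_2)=o(\varepsilon^2). \tag{21}$$

Second, $D_j/\varepsilon$ is Cauchy in $\|\cdot\|_\tau$. Given $\delta>0$, we can thus fix one difference quotient $B_0$, a bounded Følner operator, such that $\|D_j/\varepsilon-B_0\|_\tau\le\delta$ for all small $\varepsilon$. Since $\|D_j\|\le2$, (19) and (20) give
$$\varepsilon^{-1}\|D_j^*D_j\|_\tau\le2\delta+\|D_j^*B_0\|_\tau=2\delta+\|B_0^*D_j\|_\tau\le2\delta+C\varepsilon\|B_0\|.$$
Therefore
$$\|D_j^*D_j\|_\tau=o(\varepsilon). \tag{22}$$

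**Step 4: the commutator.** Put $A_j=U^*D_j\in\mathcal A$. Since $P=UU^*$,
$$\tau(D_1^*D_2)=\tau(A_1^*A_2)+\tau(D_1^*(1-P)D_2). \tag{23}$$

As $U+D_j$ is an isometry, $A_j+A_j^*=-D_j^*D_j$. So $A_j=K_j-\frac12D_j^*D_j$, where $K_j\in\mathcal A$ is skew-adjoint and $\|K_j\|_\tau=O(\varepsilon)$. The number $\tau(K_1^*K_2)=-\tau(K_1K_2)$ is real because $\tau$ is a trace on $\mathcal A$. By (22) and Cauchy–Schwarz,
$$\operatorname{Im}\tau(A_1^*A_2)=o(\varepsilon^2). \tag{24}$$

Next, $(1-P)D_j=(\alpha^j(P)-P)\alpha^j(U)$. By (6) and (20), this differs from $\varepsilon(\partial_jP)U$ by $O(\varepsilon^2)$ in $\|\cdot\|_\tau$. Hence
$$\tau(D_1^*(1-P)D_2)=\varepsilon^2\tau\big(U^*(\partial_1P)(\partial_2P)U\big)+O(\varepsilon^3).$$
Take imaginary parts in (23), use (21) and (24), and let $\varepsilon\to0$. We obtain
$$\tau(Y)=0,\qquad Y=U^*[\partial_1P,\partial_2P]U.$$

Finally, $U$ is Følner and $\|U\chi_n\|_{HS}^2=O(|Q_n|)$. So we may replace $\chi_nU$ by $U\chi_n$ in
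$$\operatorname{tr}\big(\chi_nP[\partial_1P,\partial_2P]P\chi_n\big)=\operatorname{tr}\big((\chi_nU)Y(\chi_nU)^*\big)=\operatorname{tr}(\chi_nY\chi_n)+o(|Q_n|).$$
Thus $\operatorname{Lim}c(P,Q_n)=0$. The ultrafilter was arbitrary, so $c(P,Q_n)\to0$. ∎

**Remark 3.** An exponentially localized Riesz basis satisfies all the hypotheses of Theorem C. Indeed $\|1_Q\psi_p\|^2\le Ce^{-a\operatorname{dist}(\gamma_p,Q)}$, so by Lemma 2 the sum in (4) is $O(\ell_n^{d-1})$.

## 6. The Landau level and proof of Corollary E

Let $\varphi(t)=2^{m/4}e^{-\pi|t|^2}$, and define
$$\mathcal Vf(x,\xi)=\int f(t)\varphi(t-x)e^{-2\pi i\xi\cdot t}dt.$$
This short-time Fourier transform is an isometry from $L^2(\mathbb R^m)$ into $L^2(\mathbb R^{2m})$. The projection $P_m=\mathcal V\mathcal V^*$ has a kernel of modulus $e^{-\pi|z-z'|^2/2}$. It therefore satisfies (1), and $\mathcal N(S)=|S|$. For $m=1$ it is the projection onto the lowest Landau level, for field strength $2\pi$ in a Landau gauge.

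By Plancherel's theorem,
$$\int|\mathcal Vf(x,\xi)|^2d\xi=(|f|^2*\varphi^2)(x),\qquad\int|\mathcal Vf(x,\xi)|^2dx=(|\hat f|^2*\varphi^2)(\xi). \tag{25}$$
Fix $j$ and take $X_1=x_j$, $X_2=\xi_j$. By (25) and polarization, $\mathcal V^*X_1\mathcal V=t_j$ and $\mathcal V^*X_2\mathcal V=(2\pi i)^{-1}\partial/\partial t_j$ on Schwartz functions. The canonical commutation relation gives
$$P_m[[X_1,P_m],[X_2,P_m]]P_m=[P_mX_1P_m,P_mX_2P_m]=-(2\pi i)^{-1}P_m.$$
Hence
$$c(P_m,Q)=-1\quad\text{for every cube }Q. \tag{26}$$

By Theorem C and Remark 3, $P_m$ has no exponentially localized Wannier basis. The same holds for $P_1\otimes1$ on $L^2(\mathbb R^2\times\mathbb Z^{d-2})$, whose marker is also $-1$. Theorem B applies to all these projections. This shows that (2) is the exact threshold for every $d\ge2$.

*Proof of Corollary E, part 1.* Suppose $t_jg$ and $\xi_j\hat g$ are both in $L^2$. The functions $\psi_\lambda=\mathcal V\pi(\lambda)g$, with centres $\lambda$, form a Riesz basis of $\operatorname{Ran}P_m$. They satisfy $|\psi_\lambda(z)|=|\mathcal Vg(z-\lambda)|$. So $T(r)\to0$, and (3) follows from (25).

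For any cubes $Q_n$ with side lengths tending to infinity,
$$\frac1{|Q_n|}\sum_{\lambda\notin Q_n}\|1_{Q_n}\psi_\lambda\|^2=\int|\mathcal Vg(y)|^2\,\frac{\#\{\lambda\in\Lambda\setminus Q_n:\lambda+y\in Q_n\}}{|Q_n|}\,dy .$$
By Lemma 2, the fraction is uniformly bounded and tends to zero for each $y$. Dominated convergence gives (4). Theorem C now contradicts (26). ∎

*Proof of part 2.* A weight grows at most exponentially. By (25) and submultiplicativity, $\int G(|t-a|)|f|^2dt$ is comparable to $\iint G(|x-a|)|\mathcal Vf|^2dx\,d\xi$, uniformly in $a$ and $f$. The same holds on the Fourier side. For $z=(x,\xi)$ we also have
$$G(|z|/2)\le G(|x|)+G(|\xi|)\le2G(|z|).$$

If the integral in the statement diverges, apply Theorem B to $P_m$ and pull the basis back by $\mathcal V^*$.

If it converges, a Riesz basis as in the statement gives a $G(\cdot/2)$-localized Riesz basis of $\operatorname{Ran}P_m$. Theorem A then produces an exponentially localized Wannier basis, which is impossible. ∎

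## 7. Proof of Corollary D

Theorem C and Remark 3 give (a)$\Rightarrow$(b′)$\Rightarrow$(c). Passing from integer to real $L$ changes $c(P,[-L,L)^2)$ only by $o(1)$.

*Part 1.* Since the $\partial_jP$ are bounded, $|c(P,Q)|\le C\mathcal N(Q)/|Q|$. If $C(P)\ne0$, the density hypothesis of Theorem B therefore holds, and we apply that theorem with $G(r)=(1+r)^2\log(e+r)$. Condition (a) fails because it implies (c).

The lowest Landau level has $C(P_1)=-1$ by (26). It also satisfies the uniform hypothesis of Theorem B, so the centres can be taken to be $L\mathbb Z^2$. This proves part 1.

For the rest we use two known results. Let $\tilde P$ be a projection on $\ell^2(\mathbb Z^2)$ satisfying (1).

- The marker $C(\tilde P)$ exists. Up to a sign convention, it equals the Chern number defined by the flux-insertion index ([EGS]; see also [MMP]).
- If that Chern number is zero, then $\tilde P$ has an exponentially localized Wannier basis [Bol].

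The two-dimensional marker is invariant under dilations, so both results also hold on $\ell^2(N^{-1}\mathbb Z^2)$.

**Lemma 4.** *Let $d=2$. There are $N$ and a local operator $Z:H\to\ell^2(N^{-1}\mathbb Z^2)$ with $Z^*Z=P$. The projection $\tilde P=ZZ^*$ satisfies (1), and $c(\tilde P,Q_L)-c(P,Q_L)\to0$ for $Q_L=[-L,L)^2$.*

*Proof.* For $k\in\mathbb Z^2$ let $1_k$ be the indicator of $k+[0,1)^2$. Let $\Pi_k$ be the spectral projection of $1_kP1_k$ for $[\delta,1]$, where $\delta>0$. Its rank is at most $C/\delta$. With $\Pi=\sum_k\Pi_k$,
$$\|1_k(1-\Pi)P1_l\|\le\min\{\delta^{1/2},Ce^{-\beta|k-l|}\}.$$
For small $\delta$, the Schur test gives $\|(1-\Pi)P\|\le1/2$.

Choose $N$ with $N^2\ge\sup_k\operatorname{rank}\Pi_k$. There is then a map $J:H\to\ell^2(N^{-1}\mathbb Z^2)$ with $J^*J=\Pi$ and $J1_k=1_kJ$ for all $k$. It is local. By Lemma 1,
$$Z=JP\,(P\Pi P+1-P)^{-1/2}$$
is local, and $Z^*Z=P$. The local projection $\tilde P$ satisfies (1) by (7).

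It remains to compare the markers, which is a standard computation. Call $A$ *regular* if $\|1_kA1_l\|_{HS}\le Ce^{-a|k-l|}$ for some $a>0$. Regular operators are local. They are stable under adjoints, under $\partial_j$, and under multiplication by local operators. Hence $P$, $Z=ZP$ and $\tilde P$ are regular.

Put $\tau_L(A)=|Q_L|^{-1}\operatorname{tr}(1_{Q_L}A1_{Q_L})$. A regular $A$ has $\|[1_{Q_L},A]\|_{HS}^2=O(L)$. So $\tau_L(AB)=\tau_L(BA)+o(1)$ for regular $A,B$.

Differentiating $Z=\tilde PZP$ gives
$$\partial_jZ=ZA_j+(\partial_j\tilde P)Z+Z\,\partial_jP,\qquad A_j=Z^*(\partial_jZ)P.$$
We have $P(\partial_jP)P=0$ and $\tilde P(\partial_j\tilde P)\tilde P=0$. Thus $A_j+A_j^*=P(\partial_jP)P=0$. Also the three terms above have the forms $\tilde P(\cdot)P$, $(1-\tilde P)(\cdot)P$ and $\tilde P(\cdot)(1-P)$, respectively. Cross terms therefore contribute $o(1)$, and
$$\tau_L\big((\partial_1Z)^*\partial_2Z\big)=-\tau_L(A_1A_2)+\tau_L\big(\tilde P(\partial_1\tilde P)(\partial_2\tilde P)\tilde P\big)+\tau_L\big(P(\partial_2P)(\partial_1P)P\big)+o(1).$$

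The left side is real, because $\partial_j$ multiplies the kernel of $Z$ by a purely imaginary function. The term $\tau_L(A_1A_2)$ is real up to $o(1)$, because the $A_j$ are skew-adjoint. Finally,
$$c(P,Q_L)=4\pi\operatorname{Im}\tau_L\big(P(\partial_1P)(\partial_2P)P\big),$$
and likewise for $\tilde P$. Taking imaginary parts proves the lemma. ∎

*Parts 2 and 3.* By Lemma 4 and the first quoted result, $C(P)$ exists and equals $C(\tilde P)$. If it is zero, the second quoted result gives an exponentially localized Wannier basis $(\phi_p)$ of $\tilde P$. By (7), $(Z^*\phi_p)$ is such a basis of $P$. This proves (c)$\Rightarrow$(a), and hence part 2.

Part 3 follows from part 1 when $C(P)\neq0$, and from part 2 when $C(P)=0$. ∎
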